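\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}
\newcommand{\bR}{\mathbb R}
\newcommand{\uu}{\mathbf u}
\newcommand{\zz}{\mathbf z}
\newcommand{\hh}{\mathbf h}
\newcommand{\bg}{\mathbf g}
\newcommand{\ee}{\mathbf e}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\kp}{\kappa}
\newcommand{\e}{\varepsilon}
\newcommand{\udim}{\overline{\dim}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[Generic Analyticity of the Free Boundary]{Generic Analyticity of the Whole Free Boundary in a Semilinear System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the elliptic system
\[
\Delta\uu=|\uu|^{q-1}\uu\chi_{\{|\uu|>0\}},\qquad \uu=(u^1,\dots,u^m),
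\]
with $0<q<1$ and positive boundary values. Its free boundary is known to be analytic near regular points. We prove that in every dimension $n$, if $q\ge n/(n+2)$, there are generically no other points. Along every smooth increasing family of boundary values, the whole free boundary is an analytic hypersurface, except for a closed set of parameters of Minkowski dimension less than one. This is the analogue of Schaeffer's conjecture for these exponents, and it includes the scalar Alt--Phillips equation. For the remaining exponents we bound the generic dimension of the singular set.

The proof uses neither a classification of the singular blow-ups nor their uniqueness. It combines weighted estimates for high derivatives of the solution with respect to parameters with Yomdin's reparametrization method, applied at all scales.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem setting}
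Let $D\subset\bR^n$ be a bounded smooth domain, $n\ge2$, $m\ge1$ and $0<q<1$. We consider solutions $\uu:\overline D\to\bR^m$ of
\begin{equation}\label{system}
\Delta\uu=|\uu|^{q-1}\uu\chi_{\{|\uu|>0\}}\quad\text{in }D,\qquad \uu=\bg\quad\text{on }\partial D.
\end{equation}
The system comes from a convex energy and has exactly one solution for each continuous $\bg$. We call $\bg$ \emph{positive} if all its components are strictly positive. For $m=1$ and positive data, \eqref{system} is the Alt--Phillips problem \cite{AP} with exponent $\gamma=1+q$, and the limit case $q=0$ is the classical obstacle problem. The system and its sign-changing scalar version were studied in \cite{ASUW,FS,FSW}.

Set
\[
\kp=\frac2{1-q},\qquad \alpha=(\kp(\kp-1))^{-\kp/2},\qquad \Gamma(\uu)=D\cap\partial\{|\uu|>0\}.
\]
A \emph{blow-up} at $x\in\Gamma(\uu)$ is a limit of the rescalings
\[
\uu_{x,\varrho}(y)=\varrho^{-\kp}\uu(x+\varrho y)
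\]
along a sequence $\varrho\to0$.

\begin{definition}
A point of $\Gamma(\uu)$ is \emph{regular} if one of its blow-ups is a half-space solution $\alpha(y\cdot\nu)_+^\kp\ee$, with unit vectors $\nu\in\bR^n$ and $\ee\in\bR^m$. The other points of $\Gamma(\uu)$ form the \emph{singular set} $\Sigma(\uu)$.
\end{definition}

By \cite{FSW}, the regular points form a relatively open $C^{1,\beta}$ part of $\Gamma(\uu)$. Fotouhi and Koch \cite[Theorem 1.2]{FK} proved that this part is an analytic hypersurface, and that $\uu/|\uu|$ and $|\uu|^{1/\kp}$ are analytic up to it. The question left is when this describes the whole free boundary. It does not always do so: for the solution $\alpha|x_n|^\kp\ee$, every free boundary point is singular.

For the obstacle problem, Schaeffer \cite{Sch} conjectured that singular points are absent for generic data. This was proved, along increasing families of solutions, by Monneau \cite{M} for $n=2$, by Figalli, Ros-Oton and Serra \cite{FRS} for $n\le4$, and recently by Kim \cite{K} for $n=5$. These proofs start from Caffarelli's theorem \cite{C} that singular blow-ups are unique and are quadratic polynomials. For the Alt--Phillips problem with $\gamma<1$, Fern\'andez-Real and Yu \cite{FY} showed that genericity improves the bound on the dimension of the singular set by one.

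For $0<q<1$ we know of no generic regularity theorem in the literature, and the ingredients of the case $q=0$ are missing. Already in the plane there are non-radial singular cones, in growing number as $q\to1$ \cite{BBLT}. In higher dimensions their shape is understood as $q\to0$ \cite{SY}, and uniqueness of the blow-up is known for certain classes of cones \cite{CT}.

\begin{definition}
An \emph{increasing family} is a smooth map $\partial D\times[0,1]\ni(x,t)\mapsto\bg^t(x)\in\bR^m$ such that $\bg^t$ and $\partial_t\bg^t$ are positive for all $t$. We write $\uu^t$ for the corresponding solutions of \eqref{system}, and
\[
\cT=\{t\in[0,1]:\Sigma(\uu^t)\ne\emptyset\}.
\]
\end{definition}

Below, $\udim$ is the upper Minkowski dimension. Our main result is the following.

\begin{theorem}\label{main}
Let $n\ge2$, $m\ge1$ and $\frac n{n+2}\le q<1$.
\begin{enumerate}[(i)]
\item For every increasing family, $\cT$ is compact and
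\[
\udim\cT\le\frac{3n+2}{4n+2}<1.
\]
For each $t\notin\cT$, the free boundary $\Gamma(\uu^t)$ is empty or is a compact analytic hypersurface, up to which $\uu^t/|\uu^t|$ and $|\uu^t|^{1/\kp}$ are analytic.
\item For $0\le k\le\infty$, the data whose solution has no singular point are open and dense among the positive data in $C^k(\partial D;\bR^m)$.
\end{enumerate}
\end{theorem}

It follows from an estimate that holds in all dimensions and for all exponents. Put
\begin{equation}\label{constants}
p=2\kp-2,\qquad r=\lfloor p\rfloor-1,\qquad \sigma_0=\min\Big\{2,\,1+\frac np\Big\},\qquad \lambda=\frac r{\sigma_0}.
\end{equation}

\begin{theorem}\label{general}
Let $n\ge2$, $m\ge1$ and $0<q<1$. For every increasing family:
\begin{enumerate}[(i)]
\item $\udim\cT\le(n+1)/\lambda$;
\item if $\lambda\le n+1$, then $\udim\Sigma(\uu^t)\le n+1-\lambda<n+3-\kp$ for almost every $t$.
\end{enumerate}
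\end{theorem}

Thus the generic codimension of the singular set exceeds $\kp-3$ in every dimension, and the bound on $\udim\cT$ tends to zero as $q\to1$. We do not prove the generic absence of singular points when $\lambda\le n+1$. Nor do we treat sign-changing data or families that are not smooth in $t$.

We describe the method. Singular points behave like critical points of the function that assigns to $x$ the parameter $t$ at which the free boundary passes through $x$. This function is far too rough for Sard's theorem. We show instead that the passage from one scale to the next has $r$ bounded derivatives, once the solution is expressed in a suitable unknown. Weiss' monotonicity formula implies that, at all but boundedly many scales, this passage hardly changes the rescaled solution. We can then cover the singular pairs $(x,t)$ at scale $\varrho$ by about $\varrho^{-(n+1)/\lambda}$ curved charts, on each of which $t$ varies by $O(\varrho)$.

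The covering scheme is that of Yomdin's theorem on volume growth and entropy \cite{Y87,G}, and the treatment of nearly critical values comes from his quantitative Sard theorem \cite{Y83}. The counting of bad scales is as in Cheeger and Naber \cite{CN}. The choice of test function in Lemma \ref{energy} is modelled on Schoen, Simon and Yau \cite{SSY}, and Proposition \ref{criterion} adapts Caffarelli's directional monotonicity argument \cite{C}.

\subsection{Notation}
$B_R(x)$ is the open ball in $\bR^n$ and $B_R=B_R(0)$. Inequalities between vectors are componentwise, and $\zz_-$ has components $\max(-z^i,0)$. We write $N=n+1$ and $\cQ=(0,1)^N$. Derivatives $D^jF$ carry the norm of multilinear maps.

We fix a number $\sigma$ as follows. If $n\le p$, then $\sigma=\sigma_0=1+n/p$. Otherwise $\sigma$ is any number in $(2,\kp)$, and at the end it tends to $\sigma_0=2$. In both cases $1\le\sigma<\kp$.

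Constants $c,C$ may depend on $n,m,q,\sigma$, the domain and the family. They never depend on the regularization parameter $\delta$, on the scale, or on the ratio $\theta$ between consecutive scales. Constants that depend on $\theta$ are written $C_\theta$.

\subsection{Outline of the paper}
Section \ref{sec:reg} collects basic estimates and a criterion for regular points. In Section \ref{sec:change} we regularize the system and change the unknown. Section \ref{sec:deg} contains the estimates for derivatives with respect to parameters. The two theorems are proved in Section \ref{sec:proof}. The reparametrization lemma used there is derived in the Appendix from the Yomdin--Gromov algebraic lemma.

\section{Some regularity results for positive solutions}\label{sec:reg}

We treat \eqref{system} together with its regularization. For $\delta\ge0$ consider
\begin{equation}\label{regsys}
\Delta\uu=a\uu,\qquad a=(|\uu|^2+\delta^2)^{\frac{q-1}2},
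\end{equation}
where $a\uu=0$ if $\uu=0$. The rescaling $\uu_{x,\varrho}$ solves the same system with $\delta\varrho^{-\kp}$ in place of $\delta$. All our solutions satisfy
\begin{equation}\label{cone}
u^i\ge c_0(u^1+\dots+u^m)\ge0,\qquad i=1,\dots,m,
\end{equation}
for some $c_0>0$. For positive data this follows from the maximum principle, since every linear combination $w$ of the components solves $\Delta w=aw$.

Put $V=\delta+u^1+\dots+u^m$. Where $V>0$,
\begin{equation}\label{Veq}
V^{q-1}\le a\le CV^{q-1},\qquad 0\le\Delta V=a(V-\delta)\le CV^q,
\end{equation}
and the linearization of \eqref{regsys} is $\Delta-A$, with
\[
A=a\Big(I-(1-q)\frac{\uu\otimes\uu}{|\uu|^2+\delta^2}\Big).
\]
We have $A\ge qaI$, and the off-diagonal entries of $A$ are nonpositive. Hence, if $\Delta\zz=A\zz+\mathbf f$, Kato's inequality gives
\begin{equation}\label{kato}
\Delta|\zz|\ge qa|\zz|-|\mathbf f|,\qquad
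\Delta|\zz_-|\ge qa|\zz_-|-\mathbf f\cdot\frac{\zz_-}{|\zz_-|}
\end{equation}
in the sense of distributions, the second inequality on the set $\{\zz_-\ne0\}$.

The next two facts are standard; compare \cite{AP}.

\begin{lemma}\label{growth}
\begin{enumerate}[(i)]
\item If $0\le V\le C_0$ and $0\le\Delta V\le CV^q$ in $B_R$, then $V^{1/\kp}$ is Lipschitz in $B_{R'}$ for $R'<R$, with a constant depending only on $n,q,C,C_0,R,R'$.
\item Let $w\ge0$ be continuous in $\overline{B_R(y_1)}$, with $w(y_1)>0$ and $\Delta w\ge cw^q$ in $\{w>0\}$. Then $\max_{\partial B_R(y_1)}w\ge c'R^\kp$, where $c'=c'(n,q,c)>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
{\it (i)} Fix $y\in B_{R'}$ and let $M(\varrho)=(V(y)+\varrho^\kp)^{-1}\sup_{B_\varrho(y)}V$. The Harnack inequality and Young's inequality give $M(\varrho)\le C(1+M(2\varrho)^q)$. Since $q<1$, $M$ is bounded. The gradient estimate in a ball of radius $cV(y)^{1/\kp}$ now gives
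\begin{equation}\label{gradient}
|\nabla V|\le CV^{1-1/\kp}=CV^{\frac{1+q}2}.
\end{equation}

{\it (ii)} For small $c'$, the function $w-c'|y-y_1|^\kp$ is subharmonic where it is positive. It is positive at $y_1$, hence somewhere on $\partial B_R(y_1)$.
\end{proof}

For the rest of this section $\delta=0$. Both parts of the lemma apply to $V$. So at a free boundary point $x$ the rescalings $\uu_{x,\varrho}$ are compact in $C^1_{\rm loc}$, and their limits are nonzero. Let
\[
W(x,\varrho)=\int_{B_1}\Big(|\nabla\uu_{x,\varrho}|^2+\frac2{1+q}|\uu_{x,\varrho}|^{1+q}\Big)-\kp\int_{\partial B_1}|\uu_{x,\varrho}|^2
\]
and
\[
Z_{x,\varrho}=y\cdot\nabla\uu_{x,\varrho}-\kp\uu_{x,\varrho}=\varrho\,\partial_\varrho\uu_{x,\varrho}.
\]

\begin{proposition}[Weiss' formula, see Proposition 2.3 in \cite{FSW}]\label{weiss}
We have
\[
\varrho\,\partial_\varrho W(x,\varrho)=2\int_{\partial B_1}|Z_{x,\varrho}|^2.
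\]
In particular, blow-ups are $\kp$-homogeneous.
\end{proposition}

The function $Z_{x,\varrho}$ is continuous, vanishes where $\uu_{x,\varrho}$ does, and solves the linearized system elsewhere. By \eqref{kato} its modulus is subharmonic, so
\begin{equation}\label{pinch}
\sup_{B_1}|Z_{x,\varrho}|^2\le C\int_{B_4\setminus B_2}|Z_{x,\varrho}|^2\le C\big(W(x,4\varrho)-W(x,2\varrho)\big).
\end{equation}

In the following criterion the length of $\xi$ is arbitrary. This will be essential.

\begin{proposition}\label{criterion}
There is $\eta_0=\eta_0(n,m,q,c_0)>0$ with the following property. Let $\uu$ solve \eqref{regsys} in $B_1$ with $\delta=0$, let \eqref{cone} hold, and let $0\in\Gamma(\uu)$. Suppose that for some $\xi\in\bR^n$ and all $i$,
\[
\xi\cdot\nabla u^i\ge|\nabla u^i|-\eta_0,\qquad |y\cdot\nabla\uu-\kp\uu|\le\eta_0\qquad\text{in }B_{1/2}.
\]
Then $0$ is a regular point.
\end{proposition}

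\begin{proof}
{\bf Step 1 -} Monotonicity. Let $|e|\le1/2$ and $\zz=(\xi+e)\cdot\nabla\uu-\uu$. In $B_{1/2}$,
\[
z^i\ge\tfrac12|\nabla u^i|-u^i-\eta_0\ge y\cdot\nabla u^i-u^i-\eta_0\ge-2\eta_0.
\]
So $w=|\zz_-|\le2\sqrt m\,\eta_0$, and $w$ vanishes where $\uu$ does. Elsewhere $A\uu=qa\uu$, and therefore $\Delta\zz=A\zz-(1-q)a\uu$. By \eqref{kato}, \eqref{cone} and the inequality of arithmetic and geometric means,
\[
\Delta w\ge q|\uu|^{q-1}w+(1-q)c_0|\uu|^q\ge c_0^{1-q}w^q\qquad\text{in }\{w>0\}.
\]
For small $\eta_0$, Lemma \ref{growth}(ii) forces $w=0$ in $B_{1/4}$. Hence
\begin{equation}\label{mono}
\xi\cdot\nabla u^i\ge\tfrac12|\nabla u^i|\qquad\text{in }B_{1/4}.
\end{equation}

{\bf Step 2 -} The blow-up. Let $\mathbf b$ be a blow-up at $0$, and let $V=\sum b^i$. Then $\mathbf b$ satisfies \eqref{cone} and \eqref{mono} in $\bR^n$. The cone $\Omega=\{\mathbf b\neq0\}$ is connected, because it is invariant under translation by an open convex cone of directions.

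Suppose that $\varphi>0$ and $\tilde\varphi$ solve the same equation $\Delta\varphi=\mathsf c\varphi$ in $\Omega$ and are homogeneous of the same degree. Suppose also that $|\tilde\varphi|\le C\varphi\le CV^{(1+q)/2}$ on $\Omega\cap\partial B_1$. We claim that $h=\tilde\varphi/\varphi$ is constant. On $\Omega\cap\partial B_1$ it solves $\operatorname{div}(\varphi^2\nabla h)=0$. Test with $h\chi(V/\eta)^2$, where $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. By \eqref{gradient},
\[
\int\varphi^2\chi(V/\eta)^2|\nabla h|^2\le C\eta^{-2}\int_{\{V<2\eta\}}\varphi^2|\nabla V|^2\le C\eta^{2q}.
\]
Letting $\eta\to0$ proves the claim.

With $\varphi=b^1$ and $\tilde\varphi=b^i$ we get $\mathbf b=b\,\ee$, where $|\ee|=1$ and $\Delta b=b^q$. By homogeneity $\nabla b\ne0$ in $\Omega$. So we may also take $\varphi=\xi\cdot\nabla b$ and $\tilde\varphi=\partial_ib$. It follows that $b$ is a nondecreasing function of $y\cdot\nu$ for some unit vector $\nu$. Being homogeneous, it equals $\alpha(y\cdot\nu)_+^\kp$.
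\end{proof}

\begin{corollary}\label{closed}
Let $\bg_k\to\bg$ uniformly, with $\bg$ positive, and let $\uu_k,\uu$ be the solutions of \eqref{system}. If $x_k\in\Sigma(\uu_k)$ and $x_k\to x$, then $x\in\Sigma(\uu)$.
\end{corollary}

\begin{proof}
The function $|\uu_k-\uu|$ is subharmonic, so $\uu_k\to\uu$ uniformly and in $C^1_{\rm loc}$. Hence $x\in D$, and $x\in\Gamma(\uu)$ by Lemma \ref{growth}(ii). Suppose that $x$ is regular. Then for a suitable $\varrho$ and large $k$, the function $(\uu_k)_{x_k,\varrho}$ is as close as we wish in $C^1(\overline{B_1})$ to some $\alpha(y\cdot\nu)_+^\kp\ee$ with $\ee\ge0$. Proposition \ref{criterion} with $\xi=\nu$ shows that $x_k$ is regular, a contradiction.
\end{proof}

\section{Regularization and change of unknown}\label{sec:change}

From now on an increasing family is fixed. For $0<\delta\le1$ let $\uu_\delta^t$ be the solution of \eqref{regsys} with boundary values $\bg^t$. Since $A$ is positive definite, it is unique, and it is smooth in $\overline D\times[0,1]$ by the implicit function theorem. For $d>0$ write
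\[
D_j=\{x\in D:\operatorname{dist}(x,\partial D)>jd\}.
\]

\begin{lemma}\label{family}
If $d$ is small, the following hold uniformly in $t$ and $\delta$.
\begin{enumerate}[(i)]
\item $\uu^t_\delta$ is bounded, satisfies \eqref{cone}, and converges to $\uu^t$ in $C^1(\overline D)$ as $\delta\to0$.
\item All components of $\uu_\delta^t$ are at least $c$ in $D\setminus D_5$.
\item $|\nabla u_\delta^{t,i}|\le C\partial_tu_\delta^{t,i}$ in $D_1$, for $i=1,\dots,m$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maximum principle bounds $\uu_\delta^t$, and hence its Laplacian. So $\uu^t_\delta$ is bounded in $C^{1,1/2}(\overline D)$. This gives (ii), and (i) follows by compactness and uniqueness.

The function $\zz=\partial_t\uu_\delta^t$ solves $\Delta\zz=A\zz$ and is bounded by \eqref{kato}. Near $\partial D$ the matrix $A$ is bounded, so $\zz$ is uniformly Lipschitz there. After decreasing $d$, its components are at least $c$ on $\partial D_1$. For $|e|=1$ we therefore have $C\zz-\partial_e\uu^t_\delta\ge0$ on $\partial D_1$. By the second inequality in \eqref{kato}, the same holds in $D_1$.
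\end{proof}

We cannot bound high derivatives of $\uu^t_\delta$ uniformly in $\delta$. We therefore pass to the unknown $\Psi_\delta(\uu)$, where
\[
\Psi_\delta(\uu)=(|\uu|^2+\delta^2)^n\,\uu.
\]
This is a diffeomorphism of $\bR^m$. For $\uu\ge0$ we have $D\Psi_\delta(\uu)\ge cV^{2n}I$. Hence, for $l\ge1$,
\begin{equation}\label{Psi}
|D^l\Psi_\delta(\uu)|\le CV^{2n+1-l},\qquad |D^l\Psi_\delta^{-1}(\Psi_\delta(\uu))|\le CV^{1-l(2n+1)}.
\end{equation}

Let $\rho_0=d/8$, and let $X=C(\overline{B_1};\bR^m)$ with the supremum norm. For $\varrho\le\rho_0$ define the smooth map $F_\varrho:D_4\times[0,1]\to X$ by
\begin{equation}\label{state}
F_\varrho(x,t)=\Psi_{\delta\varrho^{-\kp}}\big((\uu_\delta^t)_{x,\varrho}\big)=\varrho^{-(2n+1)\kp}\,\Psi_\delta\big(\uu_\delta^t(x+\varrho\,\cdot\,)\big).
\end{equation}
The set of singular pairs
\[
\cS=\{(x,t):x\in\Sigma(\uu^t)\}
\]
lies in $\overline{D_5}\times[0,1]$. By Lemma \ref{growth}(i),
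\begin{equation}\label{unifgrowth}
|\uu^t_{x,\varrho}(y)|\le C|y|^\kp\quad(|y|\le1),\qquad |W(x,\varrho)|\le C
\end{equation}
for $(x,t)\in\cS$ and $\varrho\le4\rho_0$.

\section{Regularity in a degenerate linearized equation}\label{sec:deg}

In this section $\delta>0$, and $\uu\ge0$ is a smooth solution of \eqref{regsys} with $V\le C_0$. Constants may depend on $C_0$ and on the radii involved. We study smooth solutions of
\begin{equation}\label{lin}
\Delta\zz=A\zz+aV\hh
\end{equation}
through the quotient and the measure
\[
Y=|\zz|/V,\qquad d\mu=aV^2\,dy.
\]
The norm of $L^s(B_R,\mu)$ is written $\|\cdot\|_{s,R}$. We call an exponent $s$ \emph{admissible} if $\frac p{p-1}\le s\le p$. The exponents $2$ and $p/j$, $1\le j\le r$, are admissible. Every admissible $s$ satisfies
\begin{equation}\label{admissible}
1\ge\frac{4(s-1)}{s^2}\ge\frac{4(p-1)}{p^2}>\frac2\kp=1-q,
\end{equation}
where the strict inequality is equivalent to $\kp>2$.

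\begin{lemma}\label{energy}
Let $s$ be admissible and let $\zz$ solve \eqref{lin} in a bounded smooth domain $\Omega$. If $\zeta$ is Lipschitz and $\zeta\zz=0$ on $\partial\Omega$, then
\[
\int_\Omega\zeta^2Y^s\,d\mu\le C\int_\Omega V^2Y^s|\nabla\zeta|^2\,dy+C\int_\Omega\zeta^2|\hh|^s\,d\mu.
\]
\end{lemma}

\begin{proof}
By \eqref{kato} and \eqref{Veq},
\[
\operatorname{div}(V^2\nabla Y)=V\Delta|\zz|-|\zz|\Delta V\ge\big(qV-(V-\delta)\big)aVY-aV^2|\hh|.
\]
Test with $\zeta^2Y^{s-1}$. If $s<2$, use $\zeta^2Y(Y+\eta)^{s-2}$ instead and let $\eta\to0$. Put $\psi=\zeta Y^{s/2}$, and choose $\beta$ with $1-q<\beta<4(p-1)/p^2$. By \eqref{admissible} and the Cauchy--Schwarz inequality,
\[
\beta\int V^2|\nabla\psi|^2+\int\big(qV-(V-\delta)\big)aV\psi^2\le C\int V^2Y^s|\nabla\zeta|^2+\int\zeta^2|\hh|Y^{s-1}d\mu.
\]
An integration by parts gives the Hardy inequality
\[
\int V^2|\nabla\psi|^2=\int|\nabla(V\psi)|^2+\int V\Delta V\,\psi^2\ge\int(V-\delta)aV\psi^2.
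\]
Since $\beta<1$, the left side of the previous estimate is at least $(q+\beta-1)\int\psi^2d\mu$. Young's inequality finishes the proof.
\end{proof}

Set $\gamma=\dfrac{p+n}{p\kp}$, and note that $r\gamma\le(p+n)/\kp\le2n+1$.

\begin{lemma}\label{local}
Let $\zz$ solve \eqref{lin} in $B_R$. For $R'<R$, admissible $s$ and any $L\ge0$, with constants that may depend on $L$,
\begin{align}
\|Y\|_{s,R'}&\le C\sup_{B_R}V^LY+C\|\hh\|_{s,R},\label{loc1}\\
\sup_{B_{R'}}V^{\gamma p/s}Y&\le C\|Y\|_{s,R}+C\sup_{B_R}V^{\gamma p/s}|\hh|.\label{loc2}
\end{align}
If $\hh=0$, then moreover
\begin{equation}\label{loc3}
|\zz|\le CV^{1-\sigma/\kp}\sup_{B_R}V^L|\zz|\qquad\text{in }B_{R'}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{loc1}, apply Lemma \ref{energy} with $\zeta=(R-|y|)^\Lambda$, and let $C$ be the constant of that lemma. Where $a(R-|y|)^2\ge2C\Lambda^2$, the term containing $\nabla\zeta$ is absorbed by the left side. Elsewhere $(R-|y|)^2\le2C\Lambda^2V^{1-q}$ by \eqref{Veq}. There $|\nabla\zeta|^2\le C'V^{Ls}$, provided $(1-q)(\Lambda-1)\ge Ls$. This proves \eqref{loc1}.

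For \eqref{loc2}, let $y\in B_{R'}$, and let $B$ be the ball with center $y$ and radius $\varrho=cV(y)^{1/\kp}$. For small $c$, Lemma \ref{growth}(i) shows that $B\subset B_R$ and that $V$ is comparable to $V(y)$ on $B$. Hence $\varrho^2a\le C$ on $B$, and $\mu(B)$ is comparable to $V(y)^{1+q+n/\kp}=V(y)^{\gamma p}$. Since $\Delta|\zz|\ge-aV|\hh|$, the mean value inequality gives
\[
Y(y)\le C\mu(B)^{-1/s}\|Y\|_{s,R}+C\sup_B|\hh|.
\]
This is \eqref{loc2}.

If $\sigma=1+n/p=\kp\gamma$, then \eqref{loc3} follows from \eqref{loc1} and \eqref{loc2} with $s=p$. Now let $2<\sigma<\kp$, and normalize $\sup_{B_R}V^L|\zz|=1$. By \eqref{loc1} with $s=2$, and since $a\ge c$, the function $\zz$ is bounded in $L^2$ on a smaller ball. As $|\zz|$ is subharmonic, $|\zz|\le C$ on a ball $B_{R''}$ with $R''>R'$.

Put $\beta=1-\sigma/\kp\in(0,q)$ and $\eta=q/\beta-1>0$. For $y_1\in B_{R'}$ let $\hat V=V+c|y-y_1|^\kp$. If $c$ is small, Young's inequality gives
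\[
c\,\Delta|y-y_1|^\kp\le\eta V^q+cV^{q-1}|y-y_1|^\kp.
\]
By \eqref{Veq} we get $\Delta\hat V\le(1+\eta)a\hat V$, and so $\Delta\hat V^\beta\le qa\hat V^\beta$. On $\partial B_{R''}$ we have $\hat V\ge c'>0$. By \eqref{kato} and the maximum principle, $|\zz|\le C\hat V^\beta$ in $B_{R''}$. At $y=y_1$ this is \eqref{loc3}.
\end{proof}

Now let $\uu$ depend in a $C^r$ way on a parameter $\omega\in\cQ$, and put
\[
Y_j=\frac{|D_\omega^j\uu|}V,\qquad H_j=\sum_{l\ge2}\ \sum_{\substack{j_1+\dots+j_l=j\\ j_1,\dots,j_l\ge1}}Y_{j_1}\cdots Y_{j_l}.
\]
The $l$-th derivative of the map $\uu\mapsto a\uu$ is bounded by $CaV^{1-l}$. So every partial derivative $\zz$ of $\uu$ of order $j$ in $\omega$ solves \eqref{lin} with
\begin{equation}\label{source}
|\hh|\le CH_j.
\end{equation}
By \eqref{Psi}, also
\begin{equation}\label{chain}
|D_\omega^j\Psi_\delta(\uu)|\le CV^{2n}|D^j_\omega\uu|+CV^{2n+1}H_j.
\end{equation}

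The next proposition is the main estimate. Its point is that the exponent in the term linear in $\e$ does not depend on the order $j$.

\begin{proposition}\label{gain}
Suppose that, at some $\omega$, we have $V\le C_0$ and $|D_\omega^j\Psi_\delta(\uu)|\le\e\le1$ in $B_1$ for $1\le j\le r$. Then, at this $\omega$,
\[
|D_\omega^j\Psi_\delta(\uu)|\le C\e V^{2n+1-\sigma/\kp}+C\e^2\qquad\text{in }B_{1/8},\quad1\le j\le r.
\]
\end{proposition}

\begin{proof}
{\bf Step 1 -} Integral bounds. By \eqref{Psi} and the chain rule, $V^LY_j\le C\e$ in $B_1$, with $L=r(2n+1)$. Choose radii $1=R_0>R_1>\dots>R_r=3/4$. We claim that
\begin{equation}\label{intbounds}
\|H_j\|_{p/j,R_{j-1}}\le C\e^2,\qquad \|Y_j\|_{p/j,R_j}\le C\e.
\end{equation}
We have $H_1=0$. For $j\ge2$, the first bound follows from H\"older's inequality and the second bound for smaller indices. The second bound for $j$ then follows from \eqref{loc1} and \eqref{source} with $s=p/j$.

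{\bf Step 2 -} Pointwise bounds. We run the same induction with \eqref{loc2}, on radii decreasing from $3/4$ to $1/2$. It gives
\begin{equation}\label{ptbounds}
H_j\le C\e^2V^{-j\gamma},\qquad Y_j\le C\e V^{-j\gamma}\qquad\text{in }B_{1/2}.
\end{equation}

{\bf Step 3 -} Splitting. Let $\zz$ be a partial derivative of $\uu$ of order $j$. Write $\zz=\zz^0+\zz^1$ in $B_{1/2}$, where $\zz^1$ solves \eqref{lin} with the same $\hh$ as $\zz$ and vanishes on $\partial B_{1/2}$. Lemma \ref{energy} with $\zeta=1$ and \eqref{intbounds} give $\|\zz^1/V\|_{p/j,1/2}\le C\e^2$. By \eqref{loc2} and \eqref{ptbounds},
\[
|\zz^1|\le C\e^2V^{1-j\gamma}\qquad\text{in }B_{1/4}.
\]
Therefore $V^{j\gamma}|\zz^0|\le C\e$ in $B_{1/4}$. The function $\zz^0$ solves \eqref{lin} with $\hh=0$, so \eqref{loc3} gives
\[
|\zz^0|\le C\e V^{1-\sigma/\kp}\qquad\text{in }B_{1/8}.
\]
We insert these two bounds and \eqref{ptbounds} into \eqref{chain}, and use $j\gamma\le2n+1$.
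\end{proof}

The same estimates give a starting point for the iteration.

\begin{proposition}\label{start}
$\|D^jF_{\rho_0}\|\le C$ on $D_4\times[0,1]$ for $1\le j\le r$, uniformly in $\delta$.
\end{proposition}

\begin{proof}
Write $\uu=\uu_\delta^t$, and consider first derivatives in $t$ alone. Let $\tilde\bg_j$ be a smooth extension of $\partial_t^j\bg^t$ that vanishes in $D_1$. On its support $V\ge c$. So $\partial_t^j\uu-\tilde\bg_j$ vanishes on $\partial D$ and solves \eqref{lin} with $|\hh|\le CH_j+C$. By Lemma \ref{energy} with $\zeta=1$, H\"older's inequality and induction, $\partial_t^j\uu/V$ is bounded in $L^{p/j}(D,\mu)$ for $j\le r$.

In $D\setminus\overline{D_5}$ we have $V\ge c$, so the system is uniformly smooth there. By interior estimates and induction on $j$, all spatial derivatives of $\partial_t^j\uu$, $0\le j\le r$, are bounded on compact subsets of $D\setminus\overline{D_5}$.

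Now define $Y_j$ and $H_j$ using all derivatives in $(x,t)$. The bounds \eqref{source} and \eqref{chain} remain valid. Apply Lemma \ref{energy} with a cutoff that is supported in $D_1$ and equals $1$ on $D_2$. The term containing its gradient is bounded by the previous paragraph. By induction, $Y_j$ is bounded in $L^{p/j}(D_1,\mu)$. As in Step 2 above, \eqref{loc2} then gives $Y_j+H_j\le CV^{-j\gamma}$ in $D_3$. The claim follows from \eqref{chain} and \eqref{state}.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{general}}\label{sec:proof}

\subsection{Singular points are nearly critical}
At a singular point, a change of $t$ cannot be compensated by a translation. The following lemma is the quantitative form of this fact.

\begin{lemma}\label{critical}
Let $\varrho\le\rho_0$, and let $\delta$ be small enough, depending on $\varrho$. Suppose that $(x,t)\in\cS$ and that the function $Z_{x,\varrho}$ formed with $\uu^t$ satisfies $\sup_{B_1}|Z_{x,\varrho}|\le\eta_0$. Then, for all $(\xi,\tau)\in\bR^n\times\bR$ with $|(\xi,\tau)|\le1$,
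\[
|\tau|\le C\varrho\,\big(1+\|DF_\varrho(x,t)(\xi,\tau)\|\big).
\]
\end{lemma}

\begin{proof}
We may assume $\tau<0$. Put $b=\|DF_\varrho(x,t)(\xi,\tau)\|$, $U_\delta=(\uu_\delta^t)_{x,\varrho}$ and $U=\uu^t_{x,\varrho}$. For small $\delta$, the function $V$ associated with $U_\delta$ is bounded in $B_1$, by \eqref{unifgrowth}. The function
\[
\zz(y)=\varrho^{-\kp}\big((\xi\cdot\nabla+\tau\partial_t)\uu_\delta^t\big)(x+\varrho y)
\]
solves the system linearized at $U_\delta$, and $V^{2n}|\zz|\le Cb$. By \eqref{loc3}, $|\zz|\le Cb$ in $B_{1/2}$. Together with Lemma \ref{family}(iii), this gives
\[
\varrho^{-1}\xi\cdot\nabla U_\delta^i\ge c|\tau|\varrho^{-1}|\nabla U_\delta^i|-Cb\qquad\text{in }B_{1/2}.
\]
For small $\delta$, Lemma \ref{family}(i) allows us to replace $U_\delta$ by $U$ at the cost of an error at most $1$. With $\xi'=\xi/(c|\tau|)$ we obtain
\[
\xi'\cdot\nabla U^i\ge|\nabla U^i|-C(1+b)\frac\varrho{|\tau|}\qquad\text{in }B_{1/2}.
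\]
Since $x$ is singular, Proposition \ref{criterion} implies $C(1+b)\varrho/|\tau|>\eta_0$.
\end{proof}

\subsection{Charts at all scales}
Fix $0<\theta\le1/8$ and put
\[
\rho_k=\theta^k\rho_0,\qquad F_k=F_{\rho_k},\qquad \e=\theta^{(2n+1)\kp},\qquad \ell=\theta^{\sigma/r}.
\]
By \eqref{state},
\begin{equation}\label{rescale}
F_{k+1}(x,t)=\e^{-1}F_k(x,t)(\theta\,\cdot\,).
\end{equation}
Only finitely many levels $k$ will be used at a time, and $\delta$ is always taken small enough for all of them.

Let $0<\eta\le\eta_0$. We call $k$ \emph{good} for $(x,t)\in\cS$ if
\[
\sup_{B_1}|Z_{x,\varrho}|\le\eta\qquad\text{for all }\varrho\in[\rho_{k+1},\rho_k],
\]
and \emph{bad} otherwise. At a good level, $|\uu^t_{x,\rho_{k+1}}-\uu^t_{x,\rho_k}|\le\eta|\log\theta|$ in $B_1$. We fix $\eta$ so small, depending on $\theta$, that for small $\delta$
\begin{equation}\label{slow}
\|F_{k+1}(x,t)-F_k(x,t)\|\le\e\qquad\text{if $k$ is good for }(x,t).
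\end{equation}
At a bad level, \eqref{pinch} gives $W(x,4\rho_k)-W(x,\rho_{k+1})\ge c\eta^2$. The intervals $[\rho_{k+1},4\rho_k]$ overlap at most twice, and $W$ is monotone and bounded. Hence each singular pair has at most $K$ bad levels, where $K$ depends on $\theta$ but not on the pair or on $\delta$.

\begin{definition}
A \emph{chart of level $k$} is a $C^r$ map $\phi=(\phi_x,\phi_t):\cQ\to D_4\times(0,1)$ such that
\[
|D\phi|\le\ell^k,\qquad \|D^j(F_k\circ\phi)\|\le\e,\qquad |D^j\phi_t|\le\rho_k\qquad(1\le j\le r).
\]
\end{definition}

By Proposition \ref{start}, the set $\cS\cap\{0<t<1\}$ is covered by the images of $C_\theta$ affine charts of level $0$. To pass from one level to the next we use the following lemma, which is proved in the Appendix.

\begin{lemma}\label{repar}
Let $X$ be a Banach space. Let $G:\cQ\to X$ and $T:\cQ\to\bR$ be of class $C^r$, with $\|D^rG\|\le1$ and $|D^rT|\le1$. Let $S\subset\cQ$ be a set such that $\operatorname{diam}G(S)\le C_1$ and
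\[
|\partial_eT|\le C_1\big(|e|+\|\partial_eG\|\big)\qquad\text{on $S$, for all }e\in\bR^N.
\]
Then $S$ is covered by the images of at most $C(N,r,C_1)$ maps $\psi\in C^r(\cQ;\cQ)$ such that the derivatives of orders $1,\dots,r$ of $\psi$, $G\circ\psi$ and $T\circ\psi$ are bounded by $1$.
\end{lemma}

\begin{proposition}\label{step}
Let $\phi$ be a chart of level $k$.
\begin{enumerate}[(i)]
\item The set $\phi(\cQ)$ is covered by $C_\theta$ charts of level $k+1$.
\item The points of $\cS\cap\phi(\cQ)$ for which $k$ is good are covered by $C_*\ell^{-N}$ charts of level $k+1$. The constant $C_*\geq1$ does not depend on $\theta$, $k$ or $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
{\it (i)} By \eqref{rescale}, $\|D^j(F_{k+1}\circ\phi)\|\le1$. Since $\e\le\min\{\theta,\ell\}$, it suffices to restrict $\phi$ to subcubes of side $\e$ and to rescale them to $\cQ$.

{\it (ii)} We may assume that such a point exists. For small $\delta$, \eqref{unifgrowth} shows that at this point
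\[
|F_k(y)|\le C(|y|^\kp+\theta^\kp)^{2n+1},\qquad y\in B_1.
\]
Along the chart, $F_k$ varies by at most $\sqrt N\e$, and we may assume $\delta\rho_k^{-\kp}\le\theta^\kp$. Therefore, for \emph{every} $\omega\in\cQ$, the solution $(\uu_\delta^{\phi_t(\omega)})_{\phi_x(\omega),\rho_k}$ satisfies
\[
V\le C\ \text{ in }B_1,\qquad V\le C\theta^\kp\ \text{ in }B_\theta.
\]
Proposition \ref{gain} and \eqref{rescale} give, for some $C_2\ge1$ and $1\le j\le r$,
\[
\|D^j(F_{k+1}\circ\phi)\|\le\e^{-1}\big(C\e\,\theta^{(2n+1)\kp-\sigma}+C\e^2\big)\le C_2\,\e\,\theta^{-\sigma}.
\]

Cover $\cQ$ by at most $C\ell^{-N}$ open subcubes of side $\ell/C_2$. Let $\tilde\phi$ be the restriction of $\phi$ to one of them, rescaled to $\cQ$, and put
\[
G=\e^{-1}F_{k+1}\circ\tilde\phi,\qquad T=\tilde\phi_t/\rho_{k+1}.
\]
Since $\ell^r=\theta^\sigma\le\theta$, we have $\|D^rG\|\le1$ and $|D^rT|\le1$. Let $S$ be the set of $\omega$ such that $\tilde\phi(\omega)$ is a singular pair for which $k$ is good. By \eqref{slow} and the bound on the variation of $F_k\circ\phi$,
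\[
\operatorname{diam}G(S)\le\sqrt N+2.
\]
Since $|D\tilde\phi|\le1$, we may apply Lemma \ref{critical} with $\varrho=\rho_{k+1}$ and $(\xi,\tau)=\partial_e\tilde\phi$. For unit vectors $e$ it gives
\[
|\partial_eT|\le C(1+\e\|\partial_eG\|)\qquad\text{on }S.
\]
Thus Lemma \ref{repar} applies with a constant $C_1$ independent of $\theta$. The resulting maps $\tilde\phi\circ\psi$ are charts of level $k+1$.
\end{proof}

\subsection{Counting the charts}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $k$, and take $\delta$ small enough for the levels $0,\dots,k$. Starting from the charts of level $0$, we apply both parts of Proposition \ref{step} to every chart, $k$ times in succession. A given singular pair is followed through part (ii) at its good levels and through part (i) at its bad levels. So we need to keep only the charts obtained with at most $K$ uses of part (i). Hence $\cS\cap\{0<t<1\}$ is covered by at most
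\[
M_k=C_\theta\,(k+1)^K\,(C_*\ell^{-N})^k
\]
charts of level $k$. The image of each has diameter at most $\sqrt N\ell^k$, and its projection to the $t$-axis lies in an interval of length $\sqrt N\rho_k$. The charts depend on $\delta$, but these bounds do not.

{\it (i)} The set $\cT\cap(0,1)$ is covered by $M_k$ intervals of length $\sqrt N\rho_0\theta^k$, for every $k$. Therefore
\[
\udim\cT\le\frac{N\sigma}r+\frac{\log C_*}{|\log\theta|}.
\]
Let $\theta\to0$, and then $\sigma\to\sigma_0$ if necessary.

{\it (ii)} Let $M_k(t)$ be the number of these charts whose interval contains $t$. Then $\int_0^1M_k(t)\,dt\le\sqrt N\rho_kM_k$. By the Borel--Cantelli lemma, for almost every $t$ we have $M_k(t)\le k^2\rho_kM_k$ for all large $k$. The set $\Sigma(\uu^t)$ is covered by $M_k(t)$ sets of diameter $\sqrt N\ell^k$. So either it is empty, or
\[
\udim\Sigma(\uu^t)\le N-\frac r\sigma+\frac{\log C_*}{|\log\ell|}.
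\]
We conclude by letting $\theta\to0$ and $\sigma\to\sigma_0$ along sequences. Finally, $\lambda\ge r/2>\kp-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The condition $q\ge n/(n+2)$ means $\kp\ge n+2$. By \eqref{constants} we then have $p\ge2n+2$, $r\ge2n+1$ and $\sigma_0\le\frac{3n+2}{2n+2}$. Theorem \ref{general}(i) gives
\[
\udim\cT\le\frac{(n+1)\sigma_0}r\le\frac{3n+2}{4n+2}.
\]
The set $\cT$ is closed by Corollary \ref{closed}. For $t\notin\cT$, the free boundary is a compact subset of $D$ that consists of regular points. The analyticity statements then follow from \cite[Theorem 1.2]{FK}. This proves (i).

In (ii), openness follows from Corollary \ref{closed}. For density, approximate the given data by smooth positive data $\bg$, and apply (i) to $\bg^t=\bg+t(1,\dots,1)$. Since $\cT$ has measure zero, there are arbitrarily small $t\notin\cT$.
\end{proof}

\section{Appendix}

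We derive Lemma \ref{repar} from the following theorem of Yomdin and Gromov \cite{Y87,G}. Complete proofs can be found in \cite{B,BN}.

\begin{theorem}[Algebraic lemma]\label{alg}
Let $E\subset[0,1]^{N'}$ be a semialgebraic set of dimension at most $N$, described by at most $\beta$ polynomial equations and inequalities of degree at most $\beta$. Then $E$ is the union of the images of at most $C(N,N',\beta,r)$ maps $\cQ\to E$ of class $C^r$ whose derivatives of orders $1,\dots,r$ are bounded by $1$.
\end{theorem}

Here a map defined on a cube of lower dimension is regarded as constant in the remaining variables. After a translation and a dilation, the theorem applies to any bounded set $E$, with derivative bounds that depend on its diameter.

\begin{proof}[Proof of Lemma \ref{repar}]
All constants in this proof depend only on $N$, $r$ and $C_1$. Let $P$ and $P_0$ be the Taylor polynomials of degree $r-1$ of $G$ and $T$ at the center of $\cQ$. The remainders $G-P$ and $T-P_0$, together with their derivatives up to order $r$, are bounded by $C$. We may assume that $S$ is nonempty and, after subtracting a constant from $G$, that $P$ vanishes at a point of $S$.

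The values of $P$ lie in a subspace of $X$ whose dimension is bounded in terms of $N$ and $r$. By John's theorem, this subspace carries a Euclidean norm $|\cdot|$ with $\|\cdot\|\le|\cdot|\le C\|\cdot\|$. By the hypotheses, for a suitable constant $C_3$ the set $S$ is contained in
\[
E=\big\{\omega\in\cQ:\ |P|^2\le C_3,\ \ |\partial_eP_0|^2\le C_3\big(|e|^2+|\partial_eP|^2\big)\text{ for all }e\in\bR^N\big\}.
\]
The second condition says that the principal minors of a symmetric polynomial matrix are nonnegative. So $E$ is semialgebraic, of bounded complexity.

Apply Theorem \ref{alg} to the graph of $P$ over $E$. It covers $E$ by at most $C$ maps $\psi:\cQ\to E$ with $|D\psi|+|D(P\circ\psi)|\le C$. By the definition of $E$, also $|D(P_0\circ\psi)|\le C$. Hence $P_0(E)$ is contained in at most $C$ intervals of length $C$.

For each such interval $J$, apply Theorem \ref{alg} to the graph of $(P,P_0)$ over $E\cap P_0^{-1}(J)$. We obtain at most $C$ maps $\psi$ that cover $E$, and for which the derivatives of orders $1,\dots,r$ of $\psi$, $P\circ\psi$ and $P_0\circ\psi$ are bounded by $C$. By the chain rule, the same holds for $(G-P)\circ\psi$ and $(T-P_0)\circ\psi$. Restricting each $\psi$ to boundedly many small subcubes and rescaling them to $\cQ$ reduces all these bounds to $1$.
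\end{proof}

\begin{thebibliography}{99}

\bibitem{}\end{thebibliography}
\vspace{-3em}
\begin{thebibliography}{99}

\bibitem{AP} H. W. Alt and D. Phillips, \emph{A free boundary problem for semilinear elliptic equations}, J. Reine Angew. Math. 368 (1986), 63--107.

\bibitem{ASUW} J. Andersson, H. Shahgholian, N. Uraltseva and G. S. Weiss, \emph{Equilibrium points of a singular cooperative system with free boundary}, Adv. Math. 280 (2015), 743--771.

\bibitem{BN} G. Binyamini and D. Novikov, \emph{The Yomdin--Gromov algebraic lemma revisited}, Arnold Math. J. 7 (2021), 419--430.

\bibitem{BBLT} L. P. Bonorino, E. H. M. Brietzke, J. P. Lukaszczyk and C. A. Taschetto, \emph{Properties of the period function for some Hamiltonian systems and homogeneous solutions of a semilinear elliptic equation}, J. Differential Equations 214 (2005), 156--175.

\bibitem{B} D. Burguet, \emph{A proof of Yomdin--Gromov's algebraic lemma}, Israel J. Math. 168 (2008), 291--316.

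\bibitem{C} L. A. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998), 383--402.

\bibitem{CT} M. Carducci and G. Tortone, \emph{Uniqueness of the blow-up for some Alt--Phillips cones}, arXiv:2606.17015.

\bibitem{CN} J. Cheeger and A. Naber, \emph{Lower bounds on Ricci curvature and quantitative behavior of singular sets}, Invent. Math. 191 (2013), 321--339.

\bibitem{FY} X. Fern\'andez-Real and H. Yu, \emph{Generic properties in free boundary problems}, arXiv:2308.13209.

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020), 181--292.

\bibitem{FK} M. Fotouhi and H. Koch, \emph{Higher regularity of the free boundary in a semilinear system}, arXiv preprint, December 2022.

\bibitem{FS} M. Fotouhi and H. Shahgholian, \emph{A semilinear PDE with free boundary}, Nonlinear Anal. 151 (2017), 145--163.

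\bibitem{FSW} M. Fotouhi, H. Shahgholian and G. S. Weiss, \emph{A free boundary problem for an elliptic system}, J. Differential Equations 284 (2021), 126--155.

\bibitem{G} M. Gromov, \emph{Entropy, homology and semialgebraic geometry}, Ast\'erisque 145--146 (1987), 225--240.

\bibitem{K} S. Kim, \emph{Generic regularity for the classical obstacle problem in dimension five}, arXiv:2611.39276.

\bibitem{M} R. Monneau, \emph{On the number of singularities for the obstacle problem in two dimensions}, J. Geom. Anal. 13 (2003), 359--389.

\bibitem{SY} O. Savin and H. Yu, \emph{Concentration of cones in the Alt--Phillips problem}, arXiv:2503.03626.

\bibitem{Sch} D. G. Schaeffer, \emph{An example of generic regularity for a non-linear elliptic equation}, Arch. Rational Mech. Anal. 57 (1974), 134--141.

\bibitem{SSY} R. Schoen, L. Simon and S.-T. Yau, \emph{Curvature estimates for minimal hypersurfaces}, Acta Math. 134 (1975), 275--288.

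\bibitem{Y83} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\bibitem{Y87} Y. Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987), 285--300.

\end{thebibliography}

\end{document}
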